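\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\im}{im}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}

\begin{document}

\title[Echelon presentations and generic relations]{Echelon presentations, generic relations, and \\ the conjectures of Fr\"oberg and Anick}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Hilbert series of generic quotients of polynomial, tensor, and exterior algebras with many generators. For every fixed degree $d$, we prove that Fr\"oberg's conjecture for $r$ forms of degree $d$ in $n$ variables holds for a proportion of the values of $r$ that tends to $1$ as $n\to\infty$. We also prove Anick's conjecture on quadratic algebras with $n$ generators and $r$ relations for all but $O(n^{3/2})$ values of $r$. The proofs use presentations that are in echelon form for several orderings at once. As an application, we determine the diagonal cohomology of the holonomy Lie algebra of a general cup product.
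\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sect:intro}

Let $V$ be a complex vector space of dimension $n$, and let $F$ be its symmetric algebra $S$, its tensor algebra $T$, or its exterior algebra $\Lambda$. We study the quotient $A$ of $F$ by $r_i$ forms of degree $i$, for $2\le i\le d$. The forms are \emph{generic} if their coefficients are algebraically independent over $\Q$. Generic forms minimize $\dim A_j$ for every $j$.

\subsection{The expected Hilbert series}
\label{intro:expected}

Counting only the syzygies forced by the multiplication rules of $F$ leads to the series
\begin{equation}
\label{eq:E}
E(t)=\sum_j E_jt^j=
\begin{cases}
(1-t)^{-n}\prod_i(1-t^i)^{r_i} & \text{if $F=S$},\\[3pt]
\big(1-nt+\sum_i r_it^i\big)^{-1} & \text{if $F=T$},\\[3pt]
(1+t)^{n}\prod_{i\text{ even}}(1-t^i)^{r_i}\prod_{i\text{ odd}}(1+t^i)^{-r_i} & \text{if $F=\Lambda$}.
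\end{cases}
\end{equation}
Let $[E]_+$ be obtained from $E$ by deleting all terms from the first non-positive one onwards. The problem is to decide when generic forms satisfy
\begin{equation}
\label{eq:conj}
\Hilb(A,t)=[E(t)]_+ .
\end{equation}

For $F=S$, Fr\"oberg \cite{Fr} conjectured in 1985 that \eqref{eq:conj} always holds. This is known for at most three variables \cite{Fr,An86} and for at most $n+1$ forms \cite{St}. For forms of a single degree $d$, Hochster and Laksov \cite{HL} proved it in degree $d+1$. Further cases are due to Aubry \cite{Au}, Migliore and Mir\'o-Roig \cite{MM}, and Boij, Dannetun, and Lundqvist \cite{BDL}, while Nenashev \cite{Ne} covered almost all $r$ when $n$ is fixed and $d\to\infty$. For fixed $d$, large $n$, and $r>n+1$, these results stop short of degree $2d$, where the first Koszul syzygies appear.

For $F=T$ and $r$ quadratic relations, \eqref{eq:conj} is Anick's conjecture \cite{An87} that the Golod--Shafarevich bound \cite{GS} is attained. Anick proved it for $r\le n^2/4$ and for $r\ge n^2/2$, and Iyudu and Shkarin \cite{IS11} proved it for $r\ge 4(n^2+n)/9$.

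Formula \eqref{eq:conj} can fail in $T$ for relations of mixed degrees, and it fails in $\Lambda$ for two quadrics in five variables. We refer to Fr\"oberg and Lundqvist \cite{FL} for a survey of all three problems.

\subsection{Algebras with many generators}
\label{intro:many}

Fix $d$, let $n\to\infty$, and suppose that each ratio $r_i/n^i$ tends to a real number $\rho_i$. Then $E_j/n^j\to g_j$, where
\begin{equation}
\label{eq:g}
g(t)=\sum_j g_j(\rho)\,t^j=
\begin{cases}
\exp\big(t-\sum_i\rho_it^i\big) & \text{if $F=S$ or $\Lambda$},\\[3pt]
\big(1-t+\sum_i\rho_it^i\big)^{-1} & \text{if $F=T$}.
\end{cases}
\end{equation}
Our main result gives the exact dimensions, not only their leading terms.

\begin{theorem}
\label{thm:main}
Let $F$ be $S$, $T$, or $\Lambda$, and let $A$ be its quotient by generic forms, with $r_i/n^i\to\rho_i$. Fix $k\ge2$. The following hold for all sufficiently large $n$.
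\begin{enumerate}
\item \label{m1} If $g_0,\dots,g_k>0$, then $\dim A_j=E_j$ for all $j\le k$.
\item \label{m2} If $g_k<0$, then $A_k=0$.
\item \label{m3} Suppose $g_k$ is the first non-positive coefficient of $g$. If $g_k<0$, then $\Hilb(A,t)=[E(t)]_+$. If $g_k=0$, these two series agree in every degree other than $k$, and in degree $k$ both coefficients are $o(n^k)$.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{cor:almost}
Fix $d\ge2$, and let $F$ be $S$, $T$, or $\Lambda$. The proportion of integers $r\in[0,\dim F_d]$ for which $r$ generic forms of degree $d$ satisfy \eqref{eq:conj} tends to $1$ as $n\to\infty$.
\end{corollary}

For comparison, in the case of quadrics the Hochster--Laksov theorem settles Fr\"oberg's conjecture for asymptotically two thirds of the values of $r$.

\subsection{Quadratic algebras}
\label{intro:quad}

For Anick's conjecture we obtain explicit ranges, valid in every characteristic. Set
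\[
\varphi_k=\frac{1}{4\cos^2(\pi/(k+1))}.
\]
These numbers decrease from $\varphi_2=1$ to the limit $1/4$. Iyudu and Shkarin \cite{IS17} showed that $\varphi_kn^2+O(n)$ quadratic relations suffice to make $A_k$ vanish. We determine the dimensions of the components that do not vanish.

\begin{theorem}
\label{thm:anick}
Suppose that $\varphi_{k+1}n^2+n\le r\le\varphi_kn^2-2kn$ for some $k\ge2$. Then over every infinite field there is an algebra with $n$ generators and $r$ quadratic relations whose Hilbert series is $[(1-nt+rt^2)^{-1}]_+$. Consequently, Anick's conjecture holds for all but $O(n^{3/2})$ values of $r$.
\end{theorem}

We do not prove either conjecture for every pair $(n,r)$. In Theorem \ref{thm:main}, one coefficient remains undetermined at the thresholds $g_k=0$. Moreover, when all the $g_j$ are positive, as happens for $\rho=0$, the theorem only covers a bounded range of degrees.

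\subsection{Echelon presentations and mildness}
\label{intro:method}

Echelon presentations also appear in the approach of Suciu and Wang \cite{SW} to cup products and holonomy Lie algebras. They recombine the relators of a group into echelon form, and then read a graded presentation off the initial terms of the Magnus expansions. For a mild presentation, in the sense of Labute and Anick, the initial terms determine the entire Hilbert series.

The algebras considered here are mostly finite-dimensional, so one cannot expect a single choice of mild initial terms. Instead, we build relators that are in echelon form for several orderings simultaneously. The initial term of a relator then depends on the factors of $V^{\otimes k}$ in which it is placed, and can be prescribed separately for each placement.

This reduces the problem to one in which the relators at different places are independent. That problem arises in the study of frustration-free Hamiltonians. Its solution was conjectured by Sattath, Morampudi, Laumann, and Moessner \cite{SMLM} and proved by He, Li, Sun, and Zhang \cite{HLSZ}. We recall their theorem in \S\ref{sect:systems}, construct the presentations in \S\ref{sect:echelon}, and prove the results above in \S\ref{sect:hilbert} and \S\ref{sect:quadratic}. In \S\ref{sect:cup} we return to cup products and holonomy Lie algebras.

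\section{Systems of local relators}
\label{sect:systems}

In this section we study tensor products with relators imposed on various subsets of the factors. Relators on different subsets need not be related in any way.

\subsection{The matching complex}
\label{subsec:matching}

A \emph{system} on a finite set $J$ consists of finite-dimensional vector spaces $V_v$, for $v\in J$, and, for each nonempty $e\subseteq J$, a finite list of elements of $V_e=\bigotimes_{v\in e}V_v$, called the relators on $e$. Let $R_e$ be the vector space with basis indexed by this list. It comes with an evaluation map $R_e\to V_e$. For $I\subseteq J$, set
\[
Q_I=V_I\Big/\sum_{e\subseteq I}(\im R_e)\otimes V_{I\setminus e}.
\]

A \emph{matching} in $I$ is a set $M=\{e_1,\dots,e_p\}$ of pairwise disjoint, nonempty subsets of $I$. Let $\det M$ be the line spanned by $e_1\wedge\dots\wedge e_p$, and put
\[
K_p(I)=\bigoplus_{|M|=p}\det M\otimes\bigotimes_{e\in M}R_e\otimes V_{I\setminus\bigcup M}.
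\]
The differential is the alternating sum over $a$ of the maps that remove $e_a$ and evaluate $R_{e_a}\to V_{e_a}$. This defines a chain complex $K(I)$ with $H_0=Q_I$. We write $\chi_I$ for its Euler characteristic.

\begin{definition}
\label{def:mild}
A system is \emph{mild} if $H_p(K(I))=0$ for all $p>0$ and all $I\subseteq J$.
\end{definition}

\begin{lemma}
\label{lem:mild}
A system is mild if and only if $\dim Q_I\le\chi_I$ for all $I\subseteq J$. Furthermore, deleting relators from a mild system yields a mild system.
\end{lemma}

\begin{proof}
Mildness gives $\dim Q_I=\chi_I$. For the converse we use induction on $|I|$, the case $I=\emptyset$ being clear. Fix $v\in I$. The matchings that avoid $v$ span the subcomplex $V_v\otimes K(I\setminus v)$. The quotient is $\bigoplus_{v\in e\subseteq I}R_e\otimes K(I\setminus e)$, shifted up by one degree. By induction, $H_p(K(I))=0$ for $p\ge2$. Hence $\dim H_1(K(I))=\dim Q_I-\chi_I\le0$.

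Now delete one relator on $e$, and let $K'(I)$ be the new complex. It differs from $K(I)$ only if $e\subseteq I$, and then $K(I)/K'(I)$ is a copy of $K(I\setminus e)$, shifted up by one degree. The exact sequence
\[
H_p(K(I\setminus e))\longrightarrow H_p(K'(I))\longrightarrow H_p(K(I))
\]
proves the second claim.
\end{proof}

\subsection{Generic systems}
\label{subsec:generic}

Fix rational numbers $\tau_e\ge0$, which we call densities, and set
\[
h_I=\sum_{M\text{ a matching in }I}(-1)^{|M|}\prod_{e\in M}\tau_e.
\]
For each $v\in I$ we have
\begin{equation}
\label{eq:rec}
h_I=h_{I\setminus v}-\sum_{v\in e\subseteq I}\tau_e\,h_{I\setminus e}.
\end{equation}
Consider systems with $\dim V_v=w$ for all $v$, and with $\tau_ew^{|e|}$ relators on $e$. For these, $\chi_I=h_Iw^{|I|}$. Let $h^+=h_J$ if $h_I>0$ for all $I\subseteq J$, and let $h^+=0$ otherwise.

The next result, together with the idea of splitting one tensor factor, is due to He, Li, Sun, and Zhang. We include a proof of the version we need.

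\begin{prop}[\cite{HLSZ}]
\label{prop:shearer}
For all sufficiently divisible $w$, generic relators satisfy $\dim Q_J\le h^+w^{|J|}$. In particular, the generic system is mild if all $h_I$ are positive, and it has $Q_J=0$ otherwise.
\end{prop}

\begin{proof}
We use induction on $|J|$, the empty case being trivial. If $h_I\le0$ for a proper subset $I$, then $Q_I=0$ by induction, and so $Q_J=0$. We may thus assume that $h_I>0$ for all proper subsets, in which case $h^+=\max(h_J,0)$. By semicontinuity, it is enough to find one system satisfying the inequality.

Fix $v\in J$, and set $\delta=\sum_{e\ni v}\tau_eh_{J\setminus e}$. By \eqref{eq:rec}, $\delta=h_{J\setminus v}-h_J$. If $\delta=0$, no relator involves $v$, and the claim follows by induction. Otherwise, for each $e\ni v$ put
\[
\theta_e=\tau_eh_{J\setminus e}/\delta,\qquad \sigma_e=\delta/h_{J\setminus e}.
\]
Then $\sum_e\theta_e=1$ and $\theta_e\sigma_e=\tau_e$. Split $V_v=\bigoplus_{e\ni v}U_e$, with $\dim U_e=\theta_ew$, and choose the relators as follows, all generic choices being independent.
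\begin{itemize}
\item On subsets that avoid $v$, take generic relators.
\item On $e=\{v\}$, take $\tau_ew$ generic elements of $U_e$.
\item On $e\supsetneq\{v\}$, take $\sigma_ew^{|e|-1}$ generic elements of $V_{e\setminus v}$, and tensor each of them with each vector in a basis of $U_e$.
\end{itemize}
Every $e$ receives $\tau_ew^{|e|}$ relators, and $Q_J$ splits into summands indexed by the spaces $U_e$.

For $e\supsetneq\{v\}$, the summand is $U_e\otimes Q'$. Here $Q'$ comes from the generic system on $J\setminus v$ in which the density on $e\setminus v$ has been raised by $\sigma_e$. For that system, $h_{J\setminus v}$ is replaced by $h_{J\setminus v}-\sigma_eh_{J\setminus e}=h_J$. By induction, $\dim Q'\le\max(h_J,0)\,w^{|J|-1}$. For $e=\{v\}$, induction bounds the dimension of the summand by
\[
\max(1-\sigma_e,0)\,\theta_ew\cdot h_{J\setminus v}\,w^{|J|-1}=\theta_e\max(h_J,0)\,w^{|J|}.
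\]
Summing over $e$ proves the inequality. The assertion about mildness follows by applying the inequality to every subset of $J$ and using Lemma \ref{lem:mild}.
\end{proof}

\section{Simultaneous echelon presentations}
\label{sect:echelon}

The system attached to an algebra is far from generic, since the same relators occur in every position. We show here that it can nevertheless degenerate to copies of a generic system. Fix $k\ge2$, and write $[k]=\{1,\dots,k\}$. Forms of degree greater than $k$ do not affect $A_j$, $E_j$, or $g_j$ for $j\le k$, so we assume $d\le k$ in this section.

\subsection{The system of a presentation}
\label{subsec:system pres}

Call $e\subseteq[k]$ \emph{admissible} if $2\le|e|\le d$ and, when $F=T$, the set $e$ is an interval. We identify $F_i$ with a subspace of $V^{\otimes i}$, namely all tensors, the symmetric tensors, or the alternating tensors. A presentation of $A$ then defines a system on $[k]$. All the spaces $V_v$ equal $V$, and the relators on an admissible set of size $i$ are the $r_i$ given forms of degree $i$, with the tensor factors taken in increasing order. Other subsets carry no relators.

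\begin{lemma}
\label{lem:average}
If the system of some presentation with $r_i$ forms of degree $i$ is mild, then the quotient by generic forms has $\dim A_j=E_j$ for all $j\le k$.
\end{lemma}

\begin{proof}
By semicontinuity, the system of the generic presentation is mild. If $F=T$, then $H_0(K([j]))=A_j$, while $\chi_{[j]}=n\chi_{[j-1]}-\sum_ir_i\chi_{[j-i]}$. Hence $\dim A_j=\chi_{[j]}=E_j$.

In the other two cases, the symmetric group $\mathfrak S_j$ acts on the complex $K([j])$ by permuting positions. A permutation of $e$ acts on $R_e$ trivially if $F=S$, and by its sign if $F=\Lambda$. Take coinvariants, after tensoring with the sign character if $F=\Lambda$. This operation is exact in characteristic zero, so it produces a resolution of $A_j$.

Consider the matchings with $p_i$ members of size $i$ for each $i$. They form a single orbit, with stabilizer $\mathfrak S_m\times\prod_i(\mathfrak S_i\wr\mathfrak S_{p_i})$, where $m=j-\sum ip_i$. Interchanging two members of size $i$ acts by $-1$ on $\det M$, and is a permutation of sign $(-1)^i$. The orbit therefore contributes
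\[
S^mV\otimes\bigotimes_i\Lambda^{p_i}\C^{r_i}
\qquad\text{or}\qquad
\Lambda^mV\otimes\bigotimes_{i\text{ even}}\Lambda^{p_i}\C^{r_i}\otimes\bigotimes_{i\text{ odd}}S^{p_i}\C^{r_i},
\]
respectively, in homological degree $\sum p_i$. By \eqref{eq:E}, the Euler characteristic is $E_j$.
\end{proof}

\subsection{The model system}
\label{subsec:model}

Set $\nu_i=1$ if $F=T$, and $\nu_i=i!$ otherwise. Given rational numbers $\rho'_i\ge0$, assign the density $\nu_i\rho'_i$ to each admissible set of size $i$, and the density $0$ to all other sets. The exponential formula and recurrence \eqref{eq:rec} give, respectively,
\begin{equation}
\label{eq:hg}
h_I=
\begin{cases}
|I|!\;g_{|I|}(\rho') & \text{if $F=S$ or $\Lambda$},\\[3pt]
\prod_{I'}g_{|I'|}(\rho') & \text{if $F=T$},
\end{cases}
\end{equation}
where $I'$ runs through the maximal intervals contained in $I$.

Fix an integer $w$ for which Proposition \ref{prop:shearer} holds, and a vector space $W$ of dimension $w$. The \emph{model} for $\rho'$ is a generic system on $[k]$ with these densities, and with all spaces equal to $W$. We denote its relators on an admissible set $e$ of size $i$ by
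\[
f_{e,a}\in W^{\otimes i},\qquad 1\le a\le s_i:=\nu_i\rho'_iw^i.
\]
The model does not depend on $n$.

\subsection{Colors and weights}
\label{subsec:weights}

Let $q=\lfloor n/w\rfloor$, and write
\begin{equation}
\label{eq:colors}
V=W_0\oplus W_1\oplus\dots\oplus W_q,
\end{equation}
where $W_1,\dots,W_q$ are copies of $W$ and $\dim W_0<w$. Vectors in $W_c$ are said to have \emph{color} $c$. For $f\in W^{\otimes i}$ and $c\in[q]^i$, let $f[c]$ be the copy of $f$ in $W_{c_1}\otimes\dots\otimes W_{c_i}$. For all other $c\in\Z^i$, set $f[c]=0$.

Choose primes $\lambda_1>\dots>\lambda_k$. For $e=\{v_1<\dots<v_i\}$, put $\lambda_e=(\lambda_{v_1},\dots,\lambda_{v_i})$. A tensor with colors $c$, placed on $e$, is given the \emph{weight} $\langle\lambda_e,c\rangle$. Weights add under tensor products over disjoint sets.

For fixed $i\ge2$, the vectors $\lambda_e$ are distinct, primitive, and have positive entries. Thus no two are proportional. By the Cauchy--Schwarz inequality, $\langle\lambda_e,\lambda_{e'}/\|\lambda_{e'}\|\rangle$ has a strict maximum at $e'=e$. Scaling these unit vectors by a large factor and rounding, we obtain vectors $u_e\in\Z^i$ such that
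\begin{equation}
\label{eq:shift}
\langle\lambda_e,u_e\rangle>\langle\lambda_e,u_{e'}\rangle
\quad\text{for all admissible $e\ne e'$ of size $i$}.
\end{equation}

Fix an integer $L$ that exceeds the absolute values of all entries of the $u_e$, and also all the numbers $2|\langle\lambda_e,\pi u_{e'}\rangle|$ with $\pi\in\mathfrak S_i$. Let $C_i$ be the set of those $c\in\Z^i$ whose entries lie in $[L+1,q-L]$ and, if $F\ne T$, satisfy $c_m-c_{m+1}\ge L$ for all $m$. Since $L$ does not depend on $n$,
\begin{equation}
\label{eq:count}
s_i\,|C_i|=\rho'_in^i+O(n^{i-1}).
\end{equation}

\subsection{The relators}
\label{subsec:relators}

Let $\Pi\colon V^{\otimes i}\to F_i$ be the identity, $\sum_\pi\pi$, or $\sum_\pi\operatorname{sgn}(\pi)\pi$, according to whether $F$ is $T$, $S$, or $\Lambda$. For $1\le a\le s_i$ and $c\in\Z^i$, define
\begin{equation}
\label{eq:omega}
\omega_{a,c}=\sum_{e\text{ admissible},\ |e|=i}\Pi\big(f_{e,a}[c+u_e]\big)\ \in F_i .
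\end{equation}
The next lemma is the echelon property of these forms.

\begin{lemma}
\label{lem:echelon}
Let $e$ be admissible of size $i$, and suppose that $c\in C_i$ or $F=T$. When placed on $e$, the form $\omega_{a,c}$ equals $f_{e,a}[c+u_e]$ plus terms of weight less than $\langle\lambda_e,c+u_e\rangle$.
\end{lemma}

\begin{proof}
The term of \eqref{eq:omega} indexed by a set $e'$ and a permutation $\pi$ has weight $\langle\lambda_e,\pi c+\pi u_{e'}\rangle$. The terms with $\pi=1$ are covered by \eqref{eq:shift}.

If $\pi\ne1$, then $F\ne T$, so the entries of $c$ decrease by steps of at least $L$. The entries of $\lambda_e$ decrease by steps of at least $1$. Sorting $\pi c$ by adjacent transpositions shows that $\langle\lambda_e,\pi c\rangle\le\langle\lambda_e,c\rangle-L$. By the choice of $L$,
\[
\langle\lambda_e,\pi c+\pi u_{e'}\rangle<\langle\lambda_e,c\rangle-L/2<\langle\lambda_e,c+u_e\rangle.\qedhere
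\]
\end{proof}

\section{Hilbert series of generic algebras}
\label{sect:hilbert}

We now prove Theorem \ref{thm:main} and Corollary \ref{cor:almost}. For parts \eqref{m1} and \eqref{m2} of the theorem, we may again assume $d\le k$.

\subsection{The positive range}
\label{subsec:positive}

Here we use a model with slightly too many relators, and discard some of them.

\begin{proof}[Proof of Theorem \ref{thm:main}\eqref{m1}]
Choose rational numbers $\rho'_i>\rho_i$ such that $g_j(\rho')>0$ for all $j\le k$. By \eqref{eq:hg} and Proposition \ref{prop:shearer}, the model for $\rho'$ is mild. By \eqref{eq:count}, for large $n$ we may select $r_i$ pairs $(a,c)$ with $1\le a\le s_i$ and $c\in C_i$. In view of Lemma \ref{lem:average}, it suffices to show that the system of the corresponding forms $\omega_{a,c}$ is mild.

Give the basis vector $(a,c)$ of $R_e$ the colors $c+u_e$, and hence the weight $\langle\lambda_e,c+u_e\rangle$. Fix $I\subseteq[k]$. By Lemma \ref{lem:echelon}, the differential of $K(I)$ does not increase weights. Moreover, the associated graded complex is the matching complex of the system whose relators on $e$ are the selected tensors $f_{e,a}[c+u_e]$.

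The differential of this graded complex preserves the color in each position. So the complex is a direct sum, indexed by the colorings $\gamma\colon I\to\{0,\dots,q\}$. Let $I'$ be the set on which $\gamma\ne0$. The summand indexed by $\gamma$ is
\[
W_0^{\otimes|I\setminus I'|}\otimes K^\gamma(I'),
\]
where $K^\gamma(I')$ is the matching complex of the model on $I'$, after deleting each relator $f_{e,a}$ for which $(a,\gamma|_e-u_e)$ was not selected. By Lemma \ref{lem:mild}, this summand has no homology in positive degrees. The weight filtration is finite, so the same is true of $K(I)$.
\end{proof}

\subsection{The vanishing range}
\label{subsec:vanishing}

This time we use a model with slightly too few relators, and spend the remainder on monomials that the model does not reach.

\begin{proof}[Proof of Theorem \ref{thm:main}\eqref{m2}]
Choose rational numbers $\rho'_i\ge0$ with $g_k(\rho')<0$, such that $\rho'_i<\rho_i$ if $\rho_i>0$, and $\rho'_i=0$ otherwise. By \eqref{eq:hg} and Proposition \ref{prop:shearer}, the model for $\rho'$ has $Q_{[k]}=0$. Since $g_k(\rho)<0$, there is an $m$ with $2\le m\le k$ and $\rho_m>0$.

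We construct a quotient that vanishes in degree $k$. It will use at most $\rho'_in^i+O(n^{i-1})$ forms of degree $i$ if $\rho_i>0$, and none if $\rho_i=0$. For large $n$ these numbers are at most $r_i$, so the generic quotient vanishes in degree $k$ as well. Monomials are taken in a basis adapted to \eqref{eq:colors}.

First let $F=S$ or $\Lambda$. Kill the $O(n^{m-1})$ monomials of degree $m$ that involve the color $0$ or a repeated color. This kills all monomials of degree $k$ with the same property. Next, for each choice of colors $1\le c_1<\dots<c_i\le q$, impose $s_i$ generic relations in $W_{c_1}\otimes\dots\otimes W_{c_i}\subset F_i$. This takes $s_i\binom qi\le\rho'_in^i$ forms. On the product of any $k$ distinct nonzero colors, these forms define a generic system with the densities of the model. Hence that product vanishes, too.

Now let $F=T$. Kill the $O(n^{m-1})$ words of length $m$ that involve the color $0$, and hence all such words of length $k$. Then impose the relations $\omega_{a,c}$, for all $a$ and all $c\in\Z^i$ with entries in $[1-L,q+L]$. There are $s_i(q+2L)^i=\rho'_in^i+O(n^{i-1})$ of them. Every $c'\in[q]^i$ can be written as $c+u_e$ for such a $c$. By Lemma \ref{lem:echelon}, the tensor $f_{e,a}[c']$, placed on $e$, is congruent to a sum of terms of lower weight. Since the model has $Q_{[k]}=0$, every word of length $k$ in nonzero colors is congruent to a combination of words of lower weight. By induction on the weight, all these words vanish.
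\end{proof}

\subsection{The full series}
\label{subsec:full}

It remains to combine the two ranges.

\begin{proof}[Proof of Theorem \ref{thm:main}\eqref{m3}]
For large $n$ and $j<k$ we have $\dim A_j=E_j>0$. This is trivial for $j\le1$, and follows from part \eqref{m1} otherwise. If $g_k<0$, then $E_k<0$ and $A_k=0$ for large $n$, which gives \eqref{eq:conj}.

Suppose $g_k=0$. Then $\rho_i>0$ for some $i\le k$. By \eqref{eq:g}, we have either
\[
g_{k+1}=g_k-\sum_i\rho_ig_{k+1-i}
\qquad\text{or}\qquad
(k+1)g_{k+1}=g_k-\sum_ii\rho_ig_{k+1-i}.
\]
In both cases $g_{k+1}<0$. Hence $E_{k+1}<0$ and $A_{k+1}=0$ for large $n$, and both series vanish above degree $k$.

Clearly, $E_k=o(n^k)$. The polynomial $\varepsilon\mapsto g_k((1-\varepsilon)\rho)$ is nonzero, as it is positive at $\varepsilon=1$. So for all small $\varepsilon>0$, either part \eqref{m1} or part \eqref{m2} applies to the quotient by only $\lfloor(1-\varepsilon)r_i\rfloor$ of the forms of degree $i$. That quotient maps onto $A$. Therefore,
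\[
\limsup_{n\to\infty}\,\dim A_k/n^k\le\max\big(g_k((1-\varepsilon)\rho),0\big),
\]
and the right side tends to $0$ with $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:almost}]
We claim that, for all $\rho>0$ outside a countable set, \eqref{eq:conj} holds for $r=\lfloor\rho n^d\rfloor$ once $n$ is large. Each $g_k$ is a nonzero polynomial in $\rho$, so we may exclude all of their roots. By Theorem \ref{thm:main}\eqref{m3}, the claim then holds whenever $g$ has a negative coefficient.

If $F=S$ or $\Lambda$, this is always the case, because the entire function $\exp(t-\rho t^d)$ tends to $0$ as $t\to+\infty$.

If $F=T$, set $\rho_*=(d-1)^{d-1}/d^d$. For $\rho>\rho_*$, the polynomial $1-t+\rho t^d$ has no positive root, and Pringsheim's theorem shows that $g$ has a negative coefficient. For $\rho<\rho_*$, divide the generators into sets $X$ and $Y$, with $|X|=\lfloor(d-1)n/d\rfloor$. For large $n$ there are at least $r$ words in $X^{d-1}Y$. These words have no overlaps, so by \cite{An82} the quotient by any $r$ of them has Hilbert series $E(t)$. The Golod--Shafarevich inequality shows that this series is minimal. The claim is proved.

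Since $\dim F_d\sim n^d/\nu_d$, the corollary follows by dominated convergence on the interval $0<\rho<1/\nu_d$.
\end{proof}

\section{Quadratic algebras}
\label{sect:quadratic}

For quadratic relations in the tensor algebra, the echelon presentation can be written down explicitly, with monomial pivots. In this section the ground field is arbitrary.

\subsection{Levels and chains}
\label{subsec:levels}

The relators below have the shape introduced by Wisliceny \cite{Wi} and developed by Iyudu and Shkarin. Those authors cover a certain set of pairs by chains, in order to force nilpotency. We will pack disjoint chains into the same set, in order to exclude syzygies. We need the following results.

\begin{theorem}[{\cite[Lem.~1.2, Thm.~1.3, and Lem.~2.2]{IS17}}]
\label{thm:IS}
Let $k\ge2$.
\begin{enumerate}
\item \label{is1} For each $n$, there is a quadratic algebra $A$ with $A_k=0$, given by $n$ generators and at most $\varphi_kn^2+\frac12(1+\varphi_k)n+\frac14$ relations.
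\item \label{is2} There are real numbers $0=\alpha_0<\alpha_1<\dots<\alpha_{k-1}=1$ such that $\alpha_m(1-\alpha_{m-1})=\varphi_k$ for $1\le m\le k-1$.
\end{enumerate}
\end{theorem}

Set $b_m=\lfloor\alpha_mn\rfloor$, and give the generator $x_i$ the \emph{level} $\ell(x_i)=m$ if $b_{m-1}<i\le b_m$. For $1\le m\le k-1$, let $B_m$ be the set of words $xy$ with $\ell(x)\ge m\ge\ell(y)$. Then $|B_m|=(n-b_{m-1})b_m$, and so
\begin{equation}
\label{eq:Bm}
\big|\,|B_m|-\varphi_kn^2\big|\le n.
\end{equation}
A \emph{full chain} is a set of words $xy$, with $\ell(x)\ge\ell(y)$, whose intervals $[\ell(y),\ell(x)]$ partition $\{1,\dots,k-1\}$. It contains exactly one word from each $B_m$.

\begin{lemma}
\label{lem:chains}
There are at least $\varphi_kn^2-2kn$ pairwise disjoint full chains.
\end{lemma}

\begin{proof}
Start one chain with each word in $B_1$. Suppose that the last word of every chain lies in $B_m$, where $m\le k-2$. The chains that must be extended are those whose last word lies in $B_m\setminus B_{m+1}$, that is, whose last interval ends at $m$. Extend as many of them as possible by distinct words from $B_{m+1}\setminus B_m$. These words have not been used before, and their intervals begin at $m+1$. Discard the chains that could not be extended.

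By \eqref{eq:Bm}, at most $\max(|B_m|-|B_{m+1}|,0)\le2n$ chains are lost at each step. Thus at least $\varphi_kn^2-n-2n(k-2)$ chains survive, and these are full.
\end{proof}

\subsection{Counting normal words}
\label{subsec:normal}

Write $(1-nt+rt^2)^{-1}=\sum_jE_jt^j$, as before.

\begin{prop}
\label{prop:explicit}
Let $A$ be the algebra whose relators are the sums of the words in $r$ pairwise disjoint full chains. Then $\dim A_j=E_j$ for all $j\le k$.
\end{prop}

\begin{proof}
Order the words of length $j$ lexicographically from the right, using a different order on the generators in each position. In position $m+1$, use any total order that refines the ranking by the function equal to $\ell(y)$ if $\ell(y)\le m$, and to $0$ otherwise.

Place a relator in positions $m$ and $m+1$. Its largest word is the one whose second letter has the greatest level not exceeding $m$. This is the unique word of its chain that lies in $B_m$. The pivots in this position therefore form a set $P_m\subseteq B_m$ of size $r$. Call a word normal if, for each $m$, its subword in positions $m$ and $m+1$ is not in $P_m$. Then $A_j$ is spanned by the normal words of length $j$. Let $N_j$ be their number.

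The first letter of a word in $P_m$ has level at least $m$, so it is never the second letter of a word in $P_{m-1}$. It follows that the non-normal words of length $j$ whose first $j-1$ letters form a normal word are exactly the products of a normal word of length $j-2$ with an element of $P_{j-1}$. Hence $N_j=nN_{j-1}-rN_{j-2}$, and $\dim A_j\le N_j=E_j$.

Finally, the Golod--Shafarevich inequality states that $(1-nt+rt^2)\Hilb(A,t)\ge1$, coefficientwise. Since $E_0,\dots,E_k\ge0$, it gives $\dim A_j\ge E_j$ for $j\le k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:anick}]
Consider the affine space of $r$-tuples of quadratic relations. The condition that $\dim A_j\le E_j$ for all $j\le k$ is Zariski open. It is nonempty by Lemma \ref{lem:chains} and Proposition \ref{prop:explicit}. The condition $A_{k+1}=0$ is also open. It is nonempty by Theorem \ref{thm:IS}\eqref{is1}, since $\varphi_{k+1}\le1/2$ and $r\ge\varphi_{k+1}n^2+n$. Over an infinite field, some algebra $A$ satisfies both conditions.

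Write $n=2\sqrt r\cos\vartheta$, with $0<\vartheta<\pi/2$. Then $E_j=r^{j/2}\sin((j+1)\vartheta)/\sin\vartheta$. As $r<\varphi_kn^2$, we have $\vartheta<\pi/(k+1)$, so $E_0,\dots,E_k$ are positive. Hence $\Hilb(A,t)\le[E(t)]_+$, and the Golod--Shafarevich inequality forces equality.

For the last assertion, take $K=\lceil n^{1/4}\rceil+2$, and recall that Anick settled the range $r\le n^2/4$. Every remaining value $r\le n^2$ lies either in $(n^2/4,\varphi_Kn^2)$, or in one of the intervals $(\varphi_kn^2-2kn,\varphi_kn^2+n)$ with $2\le k\le K$. Since $\varphi_K-1/4=O(K^{-2})$, there are $O(n^2/K^2+K^2n)=O(n^{3/2})$ such values.
\end{proof}

\section{Quadrics and cup products}
\label{sect:cup}

We end by making Theorem \ref{thm:main} explicit for quadrics in $S$ and $\Lambda$.

\subsection{Hermite thresholds}
\label{subsec:hermite}

For quadrics we have $g_j=\rho^{j/2}H_j(1/(2\sqrt\rho))/j!$, where the Hermite polynomials are defined by $\exp(2xs-s^2)=\sum_jH_j(x)s^j/j!$. For $k\ge2$, let $\xi_k$ be the largest zero of $H_k$, and set $\psi_k=1/(4\xi_k^2)$. These numbers decrease to $0$, starting with
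\[
\psi_2=\tfrac12,\qquad\psi_3=\tfrac16,\qquad\psi_4=\tfrac{3-\sqrt6}{6},\qquad\psi_5=\tfrac{5-\sqrt{10}}{30}.
\]
The zeros of consecutive Hermite polynomials interlace. So if $\psi_{k+1}<\rho<\psi_k$, then $g_0,\dots,g_k>0>g_{k+1}$. For $r/n^2\to\rho$ and $n$ large, \eqref{eq:conj} therefore holds, and the top degree of $A$ is $k$.

\begin{example}
\label{ex:twelve}
Let $A$ be the quotient of $\C[x_1,\dots,x_n]$ by $r=\lfloor n^2/12\rfloor$ generic quadrics. Since $\psi_5<1/12<\psi_4$, for large $n$ we have $A_5=0$ and
\[
\dim A_4=\binom{n+3}{4}-r\binom{n+1}{2}+\binom r2 .
\]
\end{example}

\subsection{Holonomy Lie algebras}
\label{subsec:holonomy}

Let $G$ be a finitely generated group, with cup-product map $\mu_G\colon\Lambda^2H^1(G;\C)\to H^2(G;\C)$. Its holonomy Lie algebra $\h(G)$ is generated by $H_1(G;\C)$, with relations given by the image of the dual of $\mu_G$. We write $H^j(\h(G))_j$ for the part of the $j$th Lie algebra cohomology that has internal degree $j$.

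\begin{corollary}
\label{cor:cup}
Let $\psi_{k+1}<\rho<\psi_k$, let $n$ be large, and set $r=\lfloor\rho n^2\rfloor$. There is a nonempty Zariski open set $\mathcal U$ of $r$-dimensional subspaces of $\Lambda^2\C^n$ with the following property. If $H^1(G;\C)=\C^n$ and $\ker\mu_G\in\mathcal U$, then
\[
\sum_j\dim H^j(\h(G))_j\,t^j=\big[(1+t)^n(1-t^2)^r\big]_+,
\]
and every product of $k+1$ classes in $H^1(G;\C)$ vanishes. Moreover, there are finitely presented, commutator-relators groups that satisfy these hypotheses.
\end{corollary}

\begin{proof}
Set $A=\Lambda(\C^n)/(\ker\mu_G)$. The degree $2$ part of $\h(G)$ is dual to $\ker\mu_G$, so the Chevalley--Eilenberg complex gives $H^j(\h(G))_j=A_j$. Furthermore, products of degree-one classes in $H^*(G;\C)$ factor through $A$. The dimensions of $A_0,\dots,A_{k+1}$ take their generic values on a nonempty open set $\mathcal U$. By \S\ref{subsec:hermite}, these are the values claimed, and $A_{k+1}=0$.

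Rational points are dense in the Grassmannian, so $\mathcal U$ contains one. By the Magnus expansion computation in \cite[\S5]{SW}, every finitely generated quadratic Lie algebra over $\Q$ is the holonomy Lie algebra of a finitely presented, commutator-relators group. This proves the last assertion.
\end{proof}

\end{document}
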